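\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\epsilon}
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\pf}{\noindent{\bf Proof: }}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]

\begin{document}

\title{Existence of the Turbulent Flame Speed\\ for Ignition Fronts in Space-Time Random Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that reaction-diffusion fronts with an ignition nonlinearity have a deterministic speed in every direction when they are advected by a space-time random incompressible flow in $\R^d$, $d\ge3$. The flow is renewed at unit times, has a finite range of dependence in space, and is nondegenerate. It may be Gaussian, with any intensity and any anisotropy. At time $t$ a planar front lies within $t^{5/6+\eps}$ of its deterministic position, and on large scales curved fronts obey an effective Hamilton-Jacobi equation. In flows that are random in both space and time, reaction-diffusion front speeds were known to exist for KPP reactions, where they come from a linear equation. The proof here is nonlinear. We show that hot spots cannot run ahead of the flame, and that solutions increase in time over a sublinear delay although the equation is not autonomous.
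\end{abstract}

\section{Introduction}

A premixed flame in a turbulent gas is carried by a velocity field that varies randomly in space and in time \cite{Peters,XinBook,Yak}. The main quantity of interest is the turbulent flame speed, the rate at which the wrinkled front advances over long times. Before this speed can be bounded or computed, one has to know that it exists. For Kolmogorov-Petrovsky-Piskunov (KPP) reactions this is understood, because the front is pulled by its leading edge and its speed can be read off from a linear equation. Nolen and Xin obtained the resulting variational principle for temporally random shear flows \cite{NX1} and then for general space-time random incompressible flows \cite{NX2}. In that work the KPP equation serves as a solvable stand-in for combustion. A cold mixture does not burn, however. Once the reaction has an ignition temperature, the linearized equation no longer determines the speed. In this paper we prove that the speed exists for ignition reactions in a class of space-time random flows, we estimate the rate of convergence, and we derive the large scale motion of the flame.

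We consider the equation
\begin{equation}\label{eq:main}
u_t=\tfrac12\Delta u+b(t,x)\cdot\nabla u+f(u),\qquad x\in\R^d,\quad d\ge3,
\end{equation}
for a temperature $u\in[0,1]$ with initial value $u_0$. The reaction is $f(u)=(1-u)g(u)$. The rate $g$ is Lipschitz and nondecreasing, and there are $\theta\in(0,1)$ and $\alpha>0$ such that
\[
g=0\ \text{ on }[0,\theta],\qquad g(u)\ge\alpha(u-\theta)\ \text{ on }[\theta,1].
\]
The truncated Arrhenius law $g(u)=(e^{-E/u}-e^{-E/\theta})_+$ is an example.

The flow $b$ is a random field with law $Q$. Write $b_k(t,x)=b(k+t,x)$ for $k\in\Z$ and $0\le t<1$. We assume the following.
\begin{itemize}
\item[{\bf A1:}] (Renewal) The fields $b_k$ are independent and identically distributed.
\item[{\bf A2:}] (Incompressibility) $b_0$ and $\nabla_xb_0$ extend continuously to $[0,1]\times\R^d$, and $\nabla\cdot b_0=0$.
\item[{\bf A3:}] (Stationarity and finite range) The law of $b_0$ is invariant under translations in $x$. For some $r_0<\infty$, its restrictions to any two subsets of $\R^d$ at distance more than $r_0$ are independent.
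\item[{\bf A4:}] (Moments) $E_Q[b_0]=0$, and $E_Q\exp\big(\sigma\sup_{t<1,\,|x|\le1}|b_0|^2\big)<\infty$ for some $\sigma>0$.
\item[{\bf A5:}] (Nondegeneracy) For every smooth divergence-free field $v$ on $[0,1]\times\R^d$ and all $R,\delta>0$, we have $Q\big(\sup_{t<1,\,|x|\le R}|b_0-v|<\delta\big)>0$.
\end{itemize}
No smallness or isotropy is required. For an example, let $b_0^i=\sum_j\partial_j\Psi^{ij}$, where $\Psi$ is antisymmetric and the entries $\Psi^{ij}$, $i<j$, are independent space-time white noises convolved with nonzero kernels in $C_c^\infty(\R^{1+d})$. This Gaussian field satisfies A2--A4. It satisfies A5 because every smooth divergence-free field has a stream matrix, and the translates of a nonzero compactly supported kernel span a dense subspace of $C^1$ on every compact cylinder.

The linear part of (\ref{eq:main}) generates the backward diffusion
\[
dX_s=b(t-s,X_s)\,ds+dW_s,\qquad X_0=x .
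\]
For a fixed flow we denote its law by $P^{t,x}$, and we set $\cP_{s,t}v(x)=E^{t,x}[v(X_{t-s})]$. Solutions of (\ref{eq:main}) are the bounded functions satisfying
\begin{equation}\label{eq:duh}
u(t)=\cP_{s,t}u(s)+\int_s^t\cP_{r,t}f(u(r))\,dr,
\end{equation}
and we write $u(t)=U_{s,t}u(s)$. Fix any $\theta_1\in(\theta,1)$. The arrival time of the flame at $x$ is
\[
\tau(x)=\min\{k\in\{0,1,2,\dots\}:\ u(k,x)\ge\theta_1\}.
\]
The next lemma identifies the speed. Assumptions A1--A5 are in force throughout.

\begin{lem}\label{lem:speed}
For each unit vector $e$ there is a constant $c^*(e)\in(0,\infty)$, independent of $\theta_1$, with the following property. Let $\HH=\{x\cdot e<0\}$ and $\theta_11_\HH\le u_0\le1_\HH$. Then for all $\eps,N>0$, all $r\ge1$ and all $x$ with $0\le x\cdot e\le r$,
\begin{equation}\label{eq:rate}
Q\Big(\Big|\tau(x)-\frac{x\cdot e}{c^*(e)}\Big|>r^{5/6+\eps}\Big)\le C_{\eps,N}\,r^{-N}.
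\end{equation}
\end{lem}

\begin{theo}[Speed of planar fronts]\label{th:planar}
Let $u_0$ be as in Lemma \ref{lem:speed}, and let $\eps,N>0$. Almost surely, for all large $t$ and all $|x|\le t^N$,
\begin{align*}
u(t,x)&\ge1-e^{-\sqrt t}&&\text{if }\ x\cdot e\le c^*(e)t-t^{5/6+\eps},\\
u(t,x)&\le e^{-\sqrt t}&&\text{if }\ x\cdot e\ge c^*(e)t+t^{5/6+\eps}.
\end{align*}
\end{theo}

Some restriction on $|x|$ is needed because the flow is unbounded. Now define $\bar H(p)=c^*(p/|p|)\,|p|$ and $\bar H(0)=0$. On large scales a curved flame moves with normal velocity $c^*$.

\begin{theo}[Effective motion of curved fronts]\label{th:hom}
The function $\bar H$ is Lipschitz. Let $G$ be a nonempty bounded open set, and let $\bar\tau$ be the unique continuous viscosity solution of
\begin{equation}\label{eq:eik}
\bar H(\nabla\bar\tau)=1\ \text{ in }\R^d\setminus\overline G,\qquad\bar\tau=0\ \text{ on }\overline G,\qquad\bar\tau(x)\to\infty\ \text{ as }|x|\to\infty .
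\end{equation}
For $T=1,2,\dots$ let $u^T$ solve (\ref{eq:main}) with $\theta_11_{TG}\le u^T(0)\le1_{TG}$. Almost surely, as $T\to\infty$, $u^T(Tt,Tx)$ tends to $1$ locally uniformly on $\{t>\bar\tau(x)\}$ and to $0$ locally uniformly on $\{0\le t<\bar\tau(x)\}$.
\end{theo}

The counterpart of the spreading theorems in \cite{NX1,NX2} follows. Let
\[
\mathcal W=\{x:\ x\cdot e<c^*(e)\text{ for all unit vectors }e\}.
\]

\begin{cor}[Compactly supported data]\label{cor:wulff}
Let $u_0$ have compact support. Almost surely $u(t,tx)\to0$ locally uniformly outside $\overline{\mathcal W}$ as $t\to\infty$. If $u_0\ge\theta_1$ on a ball of radius $R$, then $u(t,tx)\to1$ locally uniformly in $\mathcal W$ with a probability that tends to one as $R\to\infty$.
\end{cor}

The last probability is less than one, since the flow can extinguish any bounded flame (Lemma \ref{lem:quench}).

Ignition fronts in periodic media were constructed by Xin \cite{Xin92} and by Berestycki and Hamel \cite{BH}. In one dimension their speeds are known to exist in media that are random in space \cite{NR} or in time \cite{SS}. In several dimensions the closest results are those of Lin and Zlato\v s \cite{LZ} for isotropic media, and of Zhang and Zlato\v s \cite{ZZ1,ZZ2} for media with finite range of dependence. They concern time-independent reactions without advection, and they are unconditional for $d\le3$. Fischer and Ingmanns \cite{FI} treat curvature-driven interfaces among time-independent obstacles. For media that are random in space and time, the results known to us concern KPP reactions and the G-equation \cite{NX2,BIN,ZZ3}. Both models have a superposition principle, which (\ref{eq:main}) lacks.

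The arguments for ignition in \cite{LZ,ZZ1,ZZ2} rely on solutions with $u_t>0$. This monotonicity is used to bound the width of the reaction zone \cite{Z}, and to absorb small errors by a small shift in time. It is not available in an unsteady flow, and we replace its two uses separately.
\begin{itemize}
\item An eddy may carry a small burning spot far ahead of the flame. We exclude this by a dichotomy. If a region contains many such spots, the flow has a chance to gather them into a new flame. If it contains few, the flow has a chance to extinguish all of them at once.
\item We prove that $u$ does increase over a suitable delay, even in its exponentially small tails. The proof cuts a piece out of the dominant path in the Feynman-Kac formula. Errors can then be absorbed by deleting time intervals from the flow, which does not change its law.
\end{itemize}
The remaining steps adapt known methods. A martingale estimate followed by approximate additivity is the scheme of Armstrong and Cardaliaguet \cite{AC}, used for ignition in \cite{ZZ1}; see \cite{GZ} for a version with independent layers. The growth of hot regions comes from a block argument in the spirit of Durrett and Neuhauser \cite{DN}. The passage from planar to curved fronts follows \cite{BS,LZ}.

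Sections 2 and 3 deduce the theorems from Lemma \ref{lem:speed} and two estimates, Propositions \ref{prop:cone} and \ref{prop:stab}. Section 4 derives Lemma \ref{lem:speed} from these two estimates. Section 5 derives Proposition \ref{prop:stab} from Proposition \ref{prop:cone}, which is proved in Section 6. Section 7 lists some open questions, and the appendices contain the estimates on the diffusion $X$.

The hypotheses have real limits. Assumption A1 excludes flows with continuously decaying time correlations, and A5 excludes shear flows. Assumption A5 is used only in Section 6.2. The condition $d\ge3$ is used in Lemmas \ref{lem:block} and \ref{lem:avg}, and we do not treat planar flows.

\section{Proof of Theorem \ref{th:planar}}

Constants $C,c>0$ may depend on $d$, $f$, $\theta_1$ and $Q$. Let $L\ge1$ be a Lipschitz constant for $f$ and $g$, and let $\gamma=g(1)\le L$. We write $B(y,r)$ for open balls, $B_r=B(0,r)$, $S^r$ for the $r$-neighborhood of a set $S$, and $I_j=j+[0,1)^d$ for $j\in\Z^d$. The $\sigma$-field $\cF_k$ is generated by the flow before time $k$. A set is \emph{hot} at time $t$ if $u(t)\ge\theta_1$ on it.

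Let $T$ be a large integer. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(T^{-N})$ for every $N$, uniformly in the deterministic data involved. Polynomially many such events hold together w.o.p. A point or time is \emph{in range} if its modulus is at most a fixed power of $T$. This power is arbitrary, and we increase it without comment. We use the scales
\begin{gather*}
\ell=\lceil T^{1/30}\rceil,\qquad m=\lceil T^{2/3}\rceil,\qquad\eta=e^{-4Lm},\\
K=\lceil\sqrt m\log^6T\rceil,\qquad D=T^{2/3}\log^7T .
\end{gather*}

The Feynman-Kac formula for the difference of two solutions gives
\begin{equation}\label{eq:comp}
(U_{s,t}v-U_{s,t}v')_+\le e^{L(t-s)}\,\cP_{s,t}(v-v')_+ .
\end{equation}
We often take for $v'$ a constant in $[0,\theta]$, which is a steady solution. Incompressibility gives conservation of heat and Nash's bound \cite{Nash}:
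\begin{equation}\label{eq:nash}
\int\cP_{s,t}v=\int v,\qquad\|\cP_{s,t}v\|_\infty\le C(t-s)^{-d/2}\|v\|_1 ,
\end{equation}
where $C$ depends only on $d$. Let $X^*_s=\sup_{s'\le s}|X_{s'}-X_0|$. The following estimates are proved in Appendix A.

\begin{lem}\label{lem:X}
{\rm(i)} $E_Q\,P^{t,x}(X_s^*\ge r)\le Ce^{-cr^2/(1+s)}$ for all $t,x$ and $s,r\ge0$.

{\rm(ii)} $E_Q\sup_{I_j}\cP_{0,1}v\le C\int v(y)e^{-|y-j|}\,dy$ for all $v\ge0$.

{\rm(iii)} The following event $\cG_T$ holds w.o.p. For $t,x,s$ in range and all $y,r$,
\begin{equation}\label{eq:G}
|b(t,y)|\le\log(T+|y|),\qquad P^{t,x}(X_s^*\ge r)\le\exp\Big(\log^3T-\frac{cr^2}{1+s}\Big).
\end{equation}
\end{lem}

By (\ref{eq:comp}) and (\ref{eq:G}), information travels at finite speed. That is, there is $C_1\ge1$ such that on $\cG_T$, for $r\ge C_1(1+t-s)+\log^3T$,
\begin{equation}\label{eq:fin}
v\le v'\ \text{ on }B(x,r)\quad\Longrightarrow\quad U_{s,t}v(x)\le U_{s,t}v'(x)+e^{-r}.
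\end{equation}

Call $u_0$ \emph{admissible} if $\theta_11_S\le u_0\le1_S$ for some union $S$ of balls of radius $\ell$. A \emph{source} is a point $(s,y)$ with $s\ge0$ and $u(s,y)\ge\theta$. The first key estimate says that every source is followed, after a short delay, by a cone of burnt gas.

\begin{prop}\label{prop:cone}
There is $c_0\in(0,1)$ such that for admissible $u_0$ the following holds w.o.p. If $(s,y)$ is a source and $(s,y)$, $(t,x)$ are in range, then
\begin{equation}\label{eq:cone}
t\ge s+\ell^6,\quad|x-y|\le c_0(t-s)\quad\Longrightarrow\quad u(t,x)>1-T^{-2}.
\end{equation}
\end{prop}

It yields exponential bounds on both sides of the flame.

\begin{lem}\label{lem:tails}
On the intersection of $\cG_T$ with the event of Proposition \ref{prop:cone}, the following hold for points in range and $\ell^6\le r\le T$.

{\rm(i)} If every source $(s,y)$ with $s\le t$ satisfies $|x-y|\ge r+c_0(t-s)$, then $u(t,x)\le e^{-cr}$.

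{\rm(ii)} If $\tau(x')>t+r+1$ and $|x-x'|\le\sqrt d$, then $u(t,x)\le e^{-cr}$.

{\rm(iii)} If $(s,y)$ is a source and $|x-y|\le c_0r/2$, then $1-u(s+2r,x)\le e^{-cr}$.
\end{lem}

\pf (i) The process $u(t-s,X_s)$ is a martingale until the path meets a source, and $u_0$ vanishes away from sources. Hence $u(t,x)$ is at most the probability of meeting a source. By (\ref{eq:G}) this is at most
\[
\sum_{0\le n\le t}P^{t,x}(X^*_{n+1}\ge r+c_0n)\le\sum_{n\ge0}e^{\log^3T-c(r+n)}\le e^{-c'r}.
\]
This computation only needs $r\ge\log^4T$.

(ii) We have $u(\lceil t+r\rceil,x')<\theta_1$. By (\ref{eq:cone}), every source with $s\le t$ satisfies $|x'-y|>c_0(t+r-s)$. Apply the computation in (i) with $c_0r/2$ in place of $r$.

(iii) The function $1-u$ solves the linear equation with killing rate $g(u)$. A backward path from $(s+2r,x)$ with $X_r^*<c_0r/2$ stays for a time $r$ in the cone (\ref{eq:cone}), where $g(u)\ge\gamma/2$. So $1-u(s+2r,x)\le e^{-\gamma r/2}+P^{s+2r,x}(X_r^*\ge c_0r/2)$. \qed

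To prove Theorem \ref{th:planar}, let $t\in[T-1,T]$ and $\eps<1/6$. By stationarity and comparison, the law of $\tau(x)$ for the data $1_\HH$ or $\theta_11_\HH$ depends only on $x\cdot e$ and increases with it. We apply Lemma \ref{lem:speed} with $\eps/2$. W.o.p., for all such $t$ and all $x'\in\Z^d$ in range,
\begin{align*}
\tau(x')&\le t-2m&&\text{if }\ x'\cdot e\le c^*(e)t-t^{5/6+\eps}+\sqrt d,\\
\tau(x')&>t+m+1&&\text{if }\ x'\cdot e\ge c^*(e)t+t^{5/6+\eps}-\sqrt d .
\end{align*}
Parts (iii) and (ii) of Lemma \ref{lem:tails} give the two bounds of the theorem, with error $e^{-cm}\le e^{-\sqrt t}$. The Borel-Cantelli lemma completes the proof. \qed

\section{Proof of Theorem \ref{th:hom}}

Let $\tau[v]$ be the arrival time at the origin for the initial value $v$. The second key estimate says that enlarging the hot set by $O(m)$ and adding the temperature $\eta$ everywhere has little effect on it.

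\begin{prop}\label{prop:stab}
Fix $A>0$. Let $S$ be a union of balls of radius $\ell$, and let $0\le v\le1$ satisfy $v\le1_{S^{Am}}+\eta$ on $B_{T^2}$. There is a random variable $\tilde\tau$ with the law of $\tau[v]$ such that w.o.p.
\[
\tau[\theta_11_S]\wedge T\le\tilde\tau+D .
\]
\end{prop}

We now prove Theorem \ref{th:hom}. By (\ref{eq:cone}) and (\ref{eq:fin}) we have $c_0\le c^*\le C_1$.

{\bf Step 1:} We first check that $\bar H$ is Lipschitz and that (\ref{eq:eik}) has at most one solution. For large $r$, the solution starting from the indicator of $\{x\cdot e<-r\}$ is close to $1$ at the origin at time $(1+\delta)r/c^*(e)$. Inside $B_{Cr}$ this half-space is contained in $\{x\cdot e'<-r(1-C|e-e'|)\}$. So (\ref{eq:fin}) and Theorem \ref{th:planar} give $(1-C|e-e'|)/c^*(e')\le1/c^*(e)$, and $c^*$ is Lipschitz.

Let $\tau_1\ge0$ be a subsolution and $\tau_2$ a supersolution outside $\overline G$, with $\tau_1\le\tau_2$ on $\overline G$ and $\tau_2\to\infty$ at infinity. Let $\psi$ be smooth and bounded, with $\psi(0)=0$ and $0<\psi'\le\lambda<1$. By homogeneity, $\bar H(\nabla\psi(\tau_1))\le\lambda$ in the viscosity sense. The function $\psi(\tau_1)-\tau_2$ attains its maximum, and the usual doubling of variables shows that the maximum is not positive. Letting $\psi$ tend to the identity gives $\tau_1\le\tau_2$. Solutions of (\ref{eq:eik}) have no local minimum outside $\overline G$, so they are nonnegative, and uniqueness follows.

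{\bf Step 2:} Suppose that $G$ is a union of balls of a common radius, so that $u^T(0)$ is admissible for large $T$. Let $\tau^T$ be the arrival time of $u^T$. Almost surely, for large $T$, (\ref{eq:cone}) gives
\[
\tau^T(x')\le\tau^T(x)+|x-x'|/c_0+\ell^6+1
\]
for points in range. So every subsequence of $\tau^T(T\,\cdot)/T$ has a further subsequence converging locally uniformly to a Lipschitz function $\bar\tau$. This function vanishes on $\overline G$, and $\bar\tau\ge{\rm dist}(\cdot,G)/C_1$ by (\ref{eq:fin}). Along the subsequence, (\ref{eq:cone}) and Lemma \ref{lem:tails}(ii) give, locally uniformly,
\begin{equation}\label{eq:sub}
u^T(Tt,Tx)\to1\ \text{ if }t>\bar\tau(x),\qquad u^T(Tt,Tx)\le e^{-T^{3/4}}\ \text{ if }t<\bar\tau(x).
\end{equation}
It remains to show that $\bar\tau$ solves (\ref{eq:eik}).

Let $e$ belong to a countable dense set of directions, and let $x_1$ and $t_1,r,h>0$ be rational. Put $k=\lfloor Tt_1\rfloor$, $k'=k+\lfloor Th\rfloor$ and $\HH_T=\{(x-Tx_1)\cdot e<-Tr\}$. Almost surely, for all these parameters:
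\begin{itemize}
\item[(a)] if $r<c^*(e)h$, then $U_{k,k'}(\theta_11_{\HH_T})(Tx_1)\to1$;
\item[(b)] if $r>c^*(e)h$, then $U_{k,k'}\big(1_{\HH_T}\vee e^{-T^{3/4}}\big)(Tx_1)<\theta_1$ for large $T$.
\end{itemize}
Both follow from Lemma \ref{lem:speed} and the Borel-Cantelli lemma. For (a) we also use (\ref{eq:cone}), and for (b) we use Proposition \ref{prop:stab} with a large multiple of $T$ in place of $T$.

Suppose that a smooth function with gradient $p$ at $x_0\notin\overline G$ touches $\bar\tau$ at $x_0$. Let $e=p/|p|$, or let $e$ be arbitrary if $p=0$. For $\lambda>0$ and small $s>0$ set
\[
t_1=\bar\tau(x_0)-s,\qquad h=\lambda s,\qquad r=\lambda^2c^*(e)s,\qquad x_1=x_0 .
\]
Assume that the contact is from above and $\bar H(p)>1$. Choose $\lambda<1$ with $\lambda^2\bar H(p)>1$. Then $r<c^*(e)h$ and $\bar\tau(x_1)>t_1+h$. Moreover $\bar\tau<t_1$ on $\{(x-x_1)\cdot e\le-r\}\cap\overline{B(x_1,2C_1h)}$ when $s$ is small. These conditions are open, so we may move the parameters into the countable family. Then (\ref{eq:sub}), (\ref{eq:fin}) and (a) give $u^T(k',Tx_1)\to1$. This contradicts $\bar\tau(x_1)>t_1+h$.

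Assume next that the contact is from below and $\bar H(p)<1$. Choose $\lambda>1$ with $\lambda^2\bar H(p)<1$. Now $r>c^*(e)h$ and $\bar\tau(x_1)<t_1+h$, while $\bar\tau>t_1$ on $\{(x-x_1)\cdot e\ge-r\}\cap\overline{B(x_1,2C_1h)}$. In the same way (b) gives $\limsup u^T(k',Tx_1)\le\theta_1$, contradicting (\ref{eq:sub}). Hence $\bar\tau$ solves (\ref{eq:eik}), and by uniqueness the whole sequence converges.

{\bf Step 3:} A general $G$ lies between the union $G_\delta$ of the balls of radius $\delta$ that it contains and the neighborhood $G^\delta$. By Step 1, the corresponding solutions of (\ref{eq:eik}) differ by at most $c_0^{-1}\sup_{x\in G^\delta}{\rm dist}(x,G_\delta)$, which tends to zero with $\delta$. Their common uniform limit solves (\ref{eq:eik}) for $G$, and the theorem follows by comparison. \qed

\noindent{\bf Proof of Corollary \ref{cor:wulff}:} The first claim follows from Theorem \ref{th:planar} by comparison with half-spaces containing the support of $u_0$.

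For the second, we may center the ball at the origin. Let $\tau_0(x)=\max_e x\cdot e/c^*(e)$, so that $\mathcal W=\{\tau_0<1\}$. This is the support function of $\{\bar H\le1\}$. At $x\ne0$ its subgradients lie on the boundary of the convex hull of that set, where $\bar H\ge1$. So $\tau_0$ is a supersolution, and $\bar\tau\le\tau_0$ whenever $0\in G$. By Lemma \ref{lem:growth} below, there is an event of probability $1-o(1)$ as $R\to\infty$ on which, for each rational $\delta>0$, the ball $B_{c_0\delta T}$ is hot at time $\lceil\delta T\rceil$ for all large $T$. The proof of Theorem \ref{th:hom} used only the law of the flow for each $T$, so it applies to solutions started at that time. Thus $u(t,tx)\to1$ locally uniformly on $\{\tau_0<1-\delta\}$. \qed

\section{Proof of Lemma \ref{lem:speed}}

For $t\le T$ put $\Phi_t(v)=E_Q[\tau[v]\wedge t]$. This is nonincreasing in $v$. Under the hypotheses of Proposition \ref{prop:stab},
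\begin{equation}\label{eq:stab}
\Phi_t(\theta_11_S)\le\Phi_t(v)+2D .
\end{equation}

{\bf Step 1:} We compare the solution with indicator functions. Let $u_0$ be admissible. Let $S_k$ be the union of the balls of radius $\ell$, centered in $B_{T^3}$, that are hot at time $k$. We claim that there is a constant $A$ such that w.o.p., for $k=0$ and for all integers $k\in[m,2T]$,
\begin{equation}\label{eq:sand}
u(t)\le1_{S_k^{Am}}+\eta\quad\text{on }B_{2T^2},\qquad k\le t\le k+m .
\end{equation}
Let $k\ge m$ and $k'=k-m$. If $(s,y)$ is a source with $s\le k'$ and $|y|\le T^3/2$, then $B(y,c_0(k-s))\subset S_k$ by (\ref{eq:cone}). For large $A$, Lemma \ref{lem:tails}(i) therefore gives $u(k')\le\frac12\eta e^{-2Lm}$ on $B_{3T^2}\setminus S_k^{Am/2}$. The same bound holds trivially for $k=k'=0$. Now (\ref{eq:comp}) and (\ref{eq:fin}), applied from time $k'$, give (\ref{eq:sand}).

{\bf Step 2:} We show that $\tau=\tau[u_0]$ is concentrated. Consider the martingale $Z_j=E_Q[\tau\wedge T\,|\,\cF_{jm}]$. By A1,
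\[
Z_j=jm+\Phi_{T-jm}(u(jm))\quad\text{on }\{\tau\ge jm\}.
\]
Let $jm\le T$ and $S=S_{jm}$. W.o.p., both $u(jm)$ and $u((j+1)m)$ are at least $\theta_11_S$, by (\ref{eq:cone}), and both satisfy (\ref{eq:sand}). There are three cases.
\begin{itemize}
\item If $\tau\ge(j+1)m$, then by (\ref{eq:stab}) both $Z_j$ and $Z_{j+1}$ are within $CD$ of $jm+\Phi_{T-jm}(\theta_11_S)$.
\item If $jm\le\tau<(j+1)m$, then $0\in S^{Am}$ by (\ref{eq:sand}). Taking $v=1_{S^{Am}}$ in (\ref{eq:stab}) gives $\Phi_{T-jm}(\theta_11_S)\le2D$. So both $Z_j$ and $Z_{j+1}$ are within $CD$ of $jm$.
\item If $\tau<jm$, then $Z_{j+1}=Z_j$.
\end{itemize}
Thus the increments are at most $CD$ w.o.p., and they are always at most $T$. Burkholder's inequality bounds the $L^p$ norm of $\tau\wedge T-Z_0$ by $C_p(T/m)^{1/2}D$ for every $p\ge2$. Fix $\eps\in(0,1/6)$ and put $\cE=T^{5/6+\eps}$. Then w.o.p.
\begin{equation}\label{eq:conc}
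|\tau\wedge T-\Phi_T(u_0)|\le\cE .
\end{equation}

{\bf Step 3:} Let $v_r$ be the indicator of $\{x\cdot e<-r\}$, and let $\Theta(r)$ be the smallest median of $\tau[v_r]$. It is nondecreasing in $r$. For $0\le r\le c_0T/4$, (\ref{eq:cone}) gives $\tau[v_r]\le T/2$ w.o.p. Hence
\begin{equation}\label{eq:med}
|\Theta(r)-\Phi_T(v_r)|\le\cE,\qquad|\tau[v_r]-\Theta(r)|\le2\cE\ \text{ w.o.p.}
\end{equation}
We claim that for $r,r'\ge0$ with $r+r'\le c_0T/4$,
\begin{equation}\label{eq:add}
|\Theta(r+r')-\Theta(r)-\Theta(r')|\le C\cE .
\end{equation}
Let $u_0=v_{r+r'}$. By stationarity and comparison, (\ref{eq:med}) implies that w.o.p., for all lattice points $x$ in range,
\[
\tau(x)\le\Theta(r)+2\cE\ \text{ if }x\cdot e\le-r',\qquad\tau(x)\ge\Theta(r)-2\cE\ \text{ if }x\cdot e\ge-r' .
\]

Take $k=\lceil\Theta(r)+3\cE\rceil$. By (\ref{eq:cone}), w.o.p.\ $S_k$ contains $\{x\cdot e<-r'\}\cap B_{T^2}$. Then (\ref{eq:stab}) gives
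\[
\Phi_T(u(k))\le\Phi_T(\theta_11_{S_k})\le\Phi_T(v_{r'})+2D .
\]
Restarting at time $k$, we obtain $\Phi_T(v_{r+r'})\le k+\Phi_T(v_{r'})+3D$.

Now take $k=\lfloor\Theta(r)-3\cE\rfloor$. If $k<m$, the remaining half of (\ref{eq:add}) follows from the monotonicity of $\Theta$. Otherwise, w.o.p.\ $\tau(0)>k$ and $S_k\subset\{x\cdot e<-r'+2\ell\}$. By (\ref{eq:sand}), we may apply (\ref{eq:stab}) with $S=\{x\cdot e<-r'\}$ and $v=u(k)$. This gives $\Phi_{T-k}(u(k))\ge\Phi_{T-k}(v_{r'})-2D$. Since $k\le T/2$, restarting gives $\Phi_T(v_{r+r'})\ge k+\Phi_T(v_{r'})-3D$. This proves (\ref{eq:add}).

{\bf Step 4:} Choosing $T$ comparable to $1+r+r'$, we bound the left side of (\ref{eq:add}) by $C(1+r+r')^{5/6+\eps}$. So $2^{-n}\Theta(2^nr)$ converges as $n\to\infty$, and its limit is within $C(1+r)^{5/6+\eps}$ of $\Theta(r)$. The limit is additive and monotone in $r$, hence linear. We write it as $r/c^*(e)$. By (\ref{eq:cone}) and (\ref{eq:fin}), $c_0\le c^*(e)\le C_1$.

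As $\eps$ is arbitrary, (\ref{eq:med}) gives (\ref{eq:rate}) for $u_0=1_\HH$. Proposition \ref{prop:stab} gives the same upper bound on $\tau$ for $u_0=\theta_11_\HH$, and intermediate data follow by comparison. By (\ref{eq:cone}), changing $\theta_1$ changes the arrival times for $1_\HH$ by at most $\ell^6$ w.o.p. So $c^*$ does not depend on $\theta_1$. \qed

\section{Proof of Proposition \ref{prop:stab}}

We need the fact that even exponentially small transition probabilities depend little on where and when the path starts. The proof is in Appendix B.

\begin{lem}\label{lem:kernel}
Fix $C_2>0$. The following holds w.o.p.\ for all integers $0\le n\le C_2m$, all $k,k'\in\Z$ and $i,i',z\in\Z^d$ in range, and all $x\in I_i$, $x'\in I_{i'}$. If $P^{k,x}(X_n\in I_{i+z})\ge\eta^3$, then
\[
P^{k',x'}(X_n\in I_{i'+z})\ge e^{-\sqrt m\log^5T}\,P^{k,x}(X_n\in I_{i+z}).
\]
\end{lem}

The next lemma is the substitute for $u_t>0$.

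\begin{lem}\label{lem:mono}
There is an integer $C_2$ such that for admissible $u_0$, w.o.p., for all integers $k\ge C_2m$ and all $x$, both in range,
\begin{equation}\label{eq:mono}
u(k+K,x)\ge u(k,x)+T^{-1}\min\{u(k,x),1-u(k,x)\}-2\eta^2 .
\end{equation}
\end{lem}

\pf We work on $\cG_T$ and on the events of Proposition \ref{prop:cone} and Lemma \ref{lem:kernel}. Let $K'=\lfloor K/4\rfloor$ and $J=\sqrt m\log T$. Note that $J$, $\ell^6$ and $\sqrt m\log^5T$ are all $o(K)$. Call a path \emph{regular} if its diameter on each interval $[n,n+1]\subset[0,C_2m]$ is at most $J$. By (\ref{eq:G}), irregular paths have probability at most $\eta^3$.

{\bf Step 1:} Suppose $u(k,x)<\theta$. We may assume that $u(k,x)\ge\eta^2$ and $u(k+K,x)\le1-T^{-2}$, since otherwise (\ref{eq:mono}) is clear. We show that $u(k+K,x)\ge2u(k,x)$.

By (\ref{eq:cone}), every source $(s,y)$ with $s\le k$ satisfies
\begin{equation}\label{eq:far}
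|x-y|>c_0(k+K-s).
\end{equation}
The backward path from $(k,x)$ meets a source with probability at least $u(k,x)$. Let $\sigma$ be the first time it does so. If $C_2$ is large, (\ref{eq:far}) and (\ref{eq:G}) give $P^{k,x}(C_2m<\sigma\le k)\le\eta^3$. So regular paths with $\sigma\le C_2m$ have probability at least $u(k,x)/2$.

For such a path let $n=\lceil\sigma\rceil$. By (\ref{eq:far}) and regularity, $|X_n-x|\ge c_0(n+K')$. Divide $[0,n]$ into $\lceil n/K'\rceil$ integer intervals of length at most $K'$. On one of them the displacement is at least $c_0K'$. Stopping at the first integer time when this displacement is reached, we find integers $0\le n_1<n_2\le n$ with
\[
n_2-n_1\le K',\qquad c_0K'\le|X_{n_2}-X_{n_1}|\le c_0K'+J .
\]
Record $n_1,n_2,n$ and the cubes $I_{i_1},I_{i_2},I_{i_3}$ containing $X_{n_1},X_{n_2},X_n$. There are at most $T^C$ possible records. By (\ref{eq:G}), the move from $I_{i_1}$ to $I_{i_2}$ has probability at most $e^{-cK}$. So for some record the Markov property gives
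\[
u(k,x)\le2T^Ce^{-cK}\,P^{k,x}(X_{n_1}\in I_{i_1})\,\sup_{x'\in I_{i_2}}P^{k-n_2,x'}(X_{n-n_2}\in I_{i_3}).
\]
Both probabilities on the right exceed $\eta^3$. We now remove the middle piece and start the other two from $(k+K,x)$. With $n'=n-(n_2-n_1)$ and $i'=i_3-(i_2-i_1)$, Lemma \ref{lem:kernel} yields
\[
P^{k+K,x}(X_{n'}\in I_{i'})\ge\tfrac12T^{-C}e^{cK-2\sqrt m\log^5T}\,u(k,x)\ge4u(k,x).
\]
Let $(s,y)$ be the source met by some path with this record. Then $k+K-n'\ge s+K$, and $I_{i'}$ lies within distance $c_0K'+2J+C\le c_0K$ of $y$. By (\ref{eq:cone}), $u(k+K-n')\ge1/2$ on $I_{i'}$. Since $f\ge0$, (\ref{eq:duh}) gives $u(k+K,x)\ge2u(k,x)$.

{\bf Step 2:} Suppose $u(k,x)\ge\theta$, and let $w=1-u$. We may assume $w(k+K,x)\ge\eta^2$. We show that $w(k,x)\ge2w(k+K,x)$, which implies (\ref{eq:mono}).

Let $\sigma$ be the first time the backward path from $(k+K,x)$ meets $\{w\ge T^{-2}\}$. Before that time the killing rate $g(u)$ is at least $\gamma-LT^{-2}$. So for large $C_2$ the Feynman-Kac formula gives
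\[
w(k+K,x)\le4E^{k+K,x}\big[e^{-\gamma\sigma};\ \sigma\le C_2m,\ X\text{ regular}\big].
\]
Let $n=\lceil\sigma\rceil$. Let $n_2$ be the first integer at which $n_2=K'$ or $|X_{n_2}-x|\ge c_0K'$. Up to time $n_2$ a regular path stays in the cone (\ref{eq:cone}) of the source $(k,x)$, so $n_2<\sigma$. Record $n_2$, $n$ and the cubes $I_{i_2},I_{i_3}$ containing $X_{n_2},X_n$. The first piece contributes a factor at most $e^{-cK}$, through the killing if $n_2=K'$ and through (\ref{eq:G}) otherwise. So for some record
\[
w(k+K,x)\le T^Ce^{-cK}e^{-\gamma(n-n_2)}\sup_{x'\in I_{i_2}}P^{k+K-n_2,x'}(X_{n-n_2}\in I_{i_3}).
\]
Let $x\in I_{i_1}$, $n'=n-n_2\le k$ and $i'=i_3-(i_2-i_1)$. Let $(s,y)$ be the point of $\{w\ge T^{-2}\}$ met by some path with this record. Then $s-(k-n')\ge K/2$, and $I_{i'}$ lies within distance $c_0K/2$ of $y$. By (\ref{eq:cone}), $I_{i'}$ contains no source at time $k-n'$. The killing rate never exceeds $\gamma$, so Lemma \ref{lem:kernel} gives
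\[
w(k,x)\ge(1-\theta)e^{-\gamma n'}P^{k,x}(X_{n'}\in I_{i'})\ge2w(k+K,x).
\]
This proves the lemma. \qed

We now prove Proposition \ref{prop:stab}. Let $u$ start from $\theta_11_S$. By Lemma \ref{lem:tails}(iii) there is an integer $k_0\in[C_2m,Cm]$, with $C$ depending on $A$, such that w.o.p.\ $v\le u(k_0)+2\eta$ on $B_{T^2}$. Put $k_j=k_0+j(m+K)$. Form a new flow $\tilde b$ by joining the restrictions of $b$ to the intervals $[k_j,k_j+m)$, $j\ge0$. By A1 it has the law of $b$. Let $\tilde u$ be the solution with flow $\tilde b$ and initial value $v$, and let $\tilde\tau$ be its arrival time at the origin. Put $\eta_j=2(j+1)\eta$. We show by induction that w.o.p., for $jm\le T$,
\begin{equation}\label{eq:ind}
\tilde u(jm)\le u(k_j)+\eta_j\quad\text{on }B_{T^2-jT}.
\end{equation}

Assume this for $j$. For $k_j\le t\le k_j+m$ let $u'(t)=U_{k_j,t}\big(1\wedge(u(k_j)+\eta_j)\big)$ and $z=u'-u$. By (\ref{eq:comp}), $0\le z\le\zeta:=Te^{-3Lm}$. The function $f$ vanishes on $[0,\theta]$ and is nonincreasing near $1$. Hence $f(u')-f(u)\le C\zeta\min\{u,1-u\}$. Moreover
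\[
\cP_{s,t}u(s)\le u(t),\qquad\cP_{s,t}(1-u(s))\le e^{L(t-s)}(1-u(t)).
\]
So (\ref{eq:duh}) gives
\[
z\le\eta_j+C\zeta me^{Lm}\min\{u,1-u\}\le\eta_j+T^{-1}\min\{u,1-u\}.
\]
Lemma \ref{lem:mono} absorbs this error during the deleted interval:
\[
u'(k_j+m)\le u(k_{j+1})+\eta_j+2\eta^2 .
\]
By (\ref{eq:fin}), $\tilde u(jm+i)\le u'(k_j+i)+\eta$ on $B_{T^2-(j+1)T}$ for $0\le i\le m$. This proves (\ref{eq:ind}) for $j+1$.

Suppose finally that $\tilde\tau=jm+i\le T$ with $0\le i<m$. Then $u(k_j+i,0)\ge\theta_1-\zeta-\eta\ge\theta$. By (\ref{eq:cone}),
\[
\tau[\theta_11_S]\le k_j+i+\ell^6\le\tilde\tau+k_0+KT/m+\ell^6\le\tilde\tau+D .
\]
This completes the proof. \qed

\section{Proof of Proposition \ref{prop:cone}}

We first show that large hot balls grow at a linear rate. We then show that every source is preceded or soon followed by a large hot ball close enough to reach it.

\subsection{Growth of hot balls}

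\begin{lem}\label{lem:growth}
There is $c_0\in(0,1)$ with the following properties.

{\rm(i)} W.o.p., for all $k\in\Z$ and $t,x,y$ in range,
\[
U_{k,t}(\theta_11_{B(y,\ell)})(x)>1-T^{-2}\quad\text{if }\ t\ge k+\ell,\ \ |x-y|\le2c_0(t-k).
\]

{\rm(ii)} Let $u_0\ge\theta_11_{B_R}$. With probability $1-o(1)$ as $R\to\infty$, every ball $B_r$ with $r\ge R$ is hot at some integer time $k\le Cr^2$.
\end{lem}

\pf {\bf Step 1:} We find a profile that advances under diffusion followed by reaction. For small $\kappa>0$ let
\[
\psi(r)=\theta_1\min\{1,(2e^{-\kappa r}-1)_+\},\qquad\varphi_R(x)=\psi\big((|x|-R)/\sqrt n\big).
\]
Thus $\psi=\theta_1$ for $r\le0$, and $\psi=0$ for $r\ge r_1=\kappa^{-1}\log2$. As shown in Appendix A, $\bar\cP=E_Q\cP_{0,1}$ is the transition operator of a random walk whose steps have mean zero, Gaussian tails and a density. By the central limit theorem, uniformly in $x$ and $R\ge n/2$ as $n\to\infty$,
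\[
\bar\cP^n\varphi_R(x)=E\psi(r+\nu Z)+o(1),\qquad r=(|x|-R)/\sqrt n .
\]
Here $Z$ is standard normal and $\nu=\nu(x/|x|)\in[c,C]$.

Let $\theta_0=(\theta+\theta_1)/2$. If $r\le r_1$ and $\psi(r)\le\theta_0$, then $r\ge c/\kappa$, and for small $\kappa$
\[
E\psi(r+\nu Z)\ge\theta_1\big(2e^{-\kappa r+\kappa^2\nu^2/2}-1\big)-Ce^{-c/\kappa^2}\ge\psi(r)+c\kappa^2 .
\]
If $\psi(r)\ge\theta_0$, then $E\psi(r+\nu Z)\ge\theta_0-C\kappa\ge(\theta+\theta_0)/2$. Choose an integer $n_1$ so that the time $n_1$ map $\Xi$ of $\dot u=f(u)$ sends $(\theta+\theta_0)/2$ above $(1+\theta_1)/2$. In both cases $\Xi(E\psi(r+\nu Z))\ge\psi(r)+c\kappa^2$. Fix $\kappa$. By uniform continuity there is $\delta>0$ with
\[
\Xi\big(E\psi(r+\nu Z)\big)\ge\psi(r-\delta)+\delta\qquad\text{for }r\le r_1+\delta .
\]

In the rest of this step ``w.o.p.'' refers to $n$, and $n/2\le R\le n^2$. By (\ref{eq:duh}) and Lemma \ref{lem:avg}, w.o.p.\ $U_{0,n}\varphi_R\ge\bar\cP^n\varphi_R-o(1)$ on $B_{n^3}$. The right side varies by $o(1)$ over distances $\log^4n$. Comparing with constant data through (\ref{eq:fin}), we obtain w.o.p.
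\[
U_{0,n+n_1}\varphi_R\ge\varphi_{R+\delta\sqrt n}.
\]
Let $t_0=\lceil2r_1/\delta\rceil(n+n_1)$. We iterate, starting from $\theta_11_{B_{t_0}}\ge\varphi_{t_0-r_1\sqrt n}$. W.o.p., a hot ball $B_{t_0}$ produces a hot ball $B_{(1+v_0)t_0}$ after time $t_0$, where $v_0=r_1\sqrt n/t_0\ge ct_0^{-1/2}$.

{\bf Step 2:} Let $t_{j+1}=t_j^2$ and $v_{j+1}=v_j-C_3/t_j$, where $C_3$ is a constant independent of $n$. For large $n$ we have $4c_0:=\inf_jv_j>0$ and $v_j\le1$. Let $\cH_j(k,y)$ be the event
\[
U_{k,k+t_j}(\theta_11_{B(y,t_j)})\ge\theta_11_{B(y,(1+v_j)t_j)},
\]
and let $p_j$ be the probability that it fails. Suppose that a ball of radius $r\ge2t_j$ is hot at time $k$, and that $\cH_j(k,y)$ holds at all its lattice points. By comparison, the concentric ball of radius $r+v_jt_j-2\sqrt d$ is hot at time $k+t_j$.

Divide $[0,t_{j+1}]$ into $t_j$ intervals of length $t_j$. Call an interval \emph{bad} if $\cH_j$ fails for it at some lattice point of $B_{2t_{j+1}}$. Different intervals are independent. On $\cG_{t_{j+1}}$ a hot ball loses at most $3C_1t_j$ of its radius during a bad interval; this follows from (\ref{eq:fin}) by comparison with the constant initial value $\theta_1$. If at most two intervals are bad, the radius of $B_{t_{j+1}}$ therefore grows by at least
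\[
(t_j-2)(v_jt_j-2\sqrt d)-6C_1t_j\ge v_{j+1}t_{j+1}
\]
for a suitable $C_3$. Hence
\[
p_{j+1}\le\big(Ct_j^{2d+1}p_j\big)^3+Q(\cG_{t_{j+1}}^c).
\]
If $p_j\le t_j^{-N}$ with $N\ge12(d+1)$, the first term is at most $\frac12t_{j+1}^{-5N/4}$. Fix $n$ large. By Step 1 and induction, $p_j\le t_j^{-12(d+1)}$ for all $j$. The same inequality then gives $p_j=O(t_j^{-N})$ for every $N$.

{\bf Step 3:} For (i), choose $j$ with $\ell^{1/4}\le t_j\le\ell^{1/2}$. W.o.p.\ $\cH_j(k,y)$ holds at all lattice points in range. Then the solution starting from $\theta_11_{B(y,\ell)}$ at time $k$ is hot on $B(y,\ell+3c_0it_j)$ at time $k+it_j$. Given $t$, choose $i$ with $t_j\le t-k-it_j\le2t_j$. The hot ball contains $B(x,3C_1t_j)$. Comparing with the constant initial value $\theta_1$ through (\ref{eq:fin}) gives the lower bound $1-e^{-ct_j}$ at $(t,x)$.

For (ii), a hot ball $B_{2t_j}$ grows to $B_{2t_{j+1}}$ within $Ct_j$ intervals of length $t_j$, except with probability $Ct_j^{2d+1}p_j$. These probabilities are summable. Start from the largest $j$ with $2t_j\le R$, and stop at the first $j$ with $t_j\ge r$, for which $t_j\le r^2$. \qed

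\subsection{Ignition and quenching by the flow}

Here we use A5 together with a standard continuity property. If divergence-free flows converge locally uniformly to a bounded flow, then the solutions of (\ref{eq:main}), and those of the linear equation, converge locally uniformly for $t>0$. This follows from interior parabolic estimates and uniqueness of bounded solutions. We also use impulsive flows. If a smooth incompressible motion is run in a time $h\to0$, diffusion becomes negligible, and $\cP_{0,h}v$ converges in $L^1$ to the transported function for each $v\in L^1$.

There is a constant $V$ with the following property. If $b=0$, $0<\delta\le1-\theta$ and $|B_\varrho|=V/(4\sqrt\delta)$, then the solution starting from $(\theta+\delta)1_{B_\varrho}$ tends to $1$ locally uniformly. Indeed, since $g(u)\ge\alpha(u-\theta)$, the solution of $\dot u=f(u)$ goes from $\theta+\delta$ to $(1+\theta_1)/2$ within a time $t=C\log(2/\delta)$. At that time our solution differs from it on $B_{\varrho/2}$ by at most $Ce^{Lt-c\varrho^2/t}$, by (\ref{eq:comp}). As $\varrho\ge cV^{1/d}\delta^{-1/(2d)}$, the ball $B_{\varrho/2}$ is then hot and large, uniformly in $\delta$, provided $V$ is large. Without flow, a solution that is at least $\theta_1$ on a large enough ball tends to $1$ locally uniformly \cite{AW}.

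Given $R$, we say that $v$ has a \emph{spark} at $y$ if $v$ is $R$-Lipschitz on $B(y,R)$ and
\[
\int_{B(y,R)}(v-\theta)_+\ge V .
\]
It is important that $V$ does not depend on $R$.

\begin{lem}\label{lem:ignite}
For each $R$ there is $p>0$ such that the following holds for all large $\ell$. If $u_0$ has a spark at $y$, then with probability at least $p$ the ball $B(y,\ell)$ is hot at some integer time $k\le\ell^3$.
\end{lem}

\pf Let $y=0$. Choose $R_*$ so that the probability in Lemma \ref{lem:growth}(ii) is at least $1/2$. The set $O_\delta=\{u_0>\theta+\delta\}\cap B_R$ is open, and $\int_0^1|O_\delta|\,d\delta\ge V$. So $|O_\delta|\ge V/(2\sqrt\delta)=2|B_\varrho|$ for some $\delta$. Choose an integer $t_*\ge1$ at which the solution without flow, starting from $(\theta+\delta)1_{B_\varrho}$, exceeds $(1+\theta_1)/2$ on $B_{R_*}$.

On a fine cubic grid, more cells lie inside $O_\delta$ than meet $B_\varrho$. So some permutation of finitely many cells maps $O_\delta$ onto a set containing $B_\varrho$. For $d\ge2$, every such permutation is a limit in measure of time-one maps of smooth, compactly supported, divergence-free fields \cite{BG}. Run such a motion impulsively during $[0,h]$, and let the flow vanish afterwards. Then $u(h)\ge(\theta+\delta)1_{B_\varrho}$ up to an error that is arbitrarily small in $L^1$. By (\ref{eq:comp}) and (\ref{eq:nash}), we can arrange that $\inf_{B_{R_*}}u(t_*)>\theta_1$.

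This argument uses only $u_01_{B_R}$. The strict inequality persists for flows that are uniformly close to the chosen one on a large cylinder, an event of positive probability by A1 and A5. By (\ref{eq:comp}) it also persists for data that are uniformly close to $u_0$ on $B_R$. Sparks form a compact subset of $C(\overline{B_R})$, so finitely many such neighborhoods cover them. Thus $B_{R_*}$ is hot at a bounded integer time, with probability bounded below. Lemma \ref{lem:growth}(ii) finishes the proof. \qed

The next lemma uses quenching by a strong shear, a mechanism studied in \cite{CKR}.

\begin{lem}\label{lem:quench}
For each $V_1$ there is $q_0>0$ such that, if $|O|\le V_1$, then with probability at least $q_0$
\[
U_{0,2}\big(\tfrac\theta4\vee1_O\big)\le\tfrac{3\theta}4\quad\text{on }\R^d .
\]
\end{lem}

\pf By (\ref{eq:comp}), the solution at time $1$ is at most $\theta/4+e^L\cP_{0,1}1_O$. By Lemma \ref{lem:X}(ii), the expected number of cubes $I_j$ on which it exceeds $\theta/2$ somewhere is at most $CV_1$. So with probability at least $1/2$ there are at most $n_0=\lceil2CV_1\rceil$ such cubes. Condition on $\cF_1$, and let $\delta=\theta e^{-L}/(4n_0)$. By (\ref{eq:comp}), it suffices to have $\cP_{1,2}1_{I_j}\le\delta$ for each of these cubes.

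The shear $x\mapsto x+A\sin(2\pi x_2)e_1$ maps $I_j$ to a set that meets every unit cube in volume at most $CA^{-1/2}$. Let $v$ be the flow that performs this shear impulsively at time $1$ and then vanishes. It is bounded and $\Z^d$-periodic. For large $A$, and with this flow, $\cP_{1,3/2}1_{I_j}$ is at most $\delta/2$ plus a function that is arbitrarily small in $L^1$. The same holds if $|b-v|<\delta'$ on $[1,2)\times B(j,R')$, for suitable $\delta'$ and $R'$. Here local convergence implies $L^1$ convergence, because the total mass is one. Then (\ref{eq:nash}) gives $\cP_{1,2}1_{I_j}\le\delta$.

Group the balls $B(j,R')$ into clusters that are more than $r_0$ apart and have diameter at most $n_0(2R'+r_0)$. By A3 and A5, the required events for different clusters are independent, and their probabilities are bounded below. \qed

\subsection{Hot spots do not run ahead}

Let $M$ be a large integer, and define sparks with $R=c_0M/4$. The next lemma shows that, unless a spark forms, the reaction cannot cross a distance $R$ in time $M$.

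\begin{lem}\label{lem:block}
Let $u_0\le\theta/8$ on $B_R$ and $0\le t\le M$. The probability that $u(t,0)>\theta$, although none of $u(1),\dots,u(\lfloor t\rfloor)$ has a spark at $0$, is $O(M^{-N})$ for every $N$, uniformly in $u_0$ and $t$.
\end{lem}

\pf Suppose that $\cG_M$ holds and that there is no such spark. Interior estimates give $|\nabla u(k)|\le C\log M\le R$ on $B_R$ for $1\le k\le M$. So $\int_{B_R}(u(k)-\theta)_+<V$ for all integers $0\le k\le t$. By (\ref{eq:comp}), (\ref{eq:nash}) and (\ref{eq:G}),
\[
\int_{B_{R/2}}f(u(s))\le Le^L(V+1),\qquad0\le s\le t .
\]
Let $w(s)=\int_0^s\cP_{r,s}\big[f(u(r))1_{B_{R/2}}\big]dr$. By (\ref{eq:duh}) and (\ref{eq:G}), we have $u(s)\le\theta/8+w(s)+o(1)$ on $B_{R/4}$. Interpolating between the $L^1$ and $L^\infty$ bounds in (\ref{eq:nash}) gives
\[
\|w(s)\|_{L^4}\le C\int_0^\infty\min\{1,r^{-3d/8}\}\,dr\le C,
\]
because $d\ge3$. So there is $V_1$, independent of $M$, such that the sets $O_k=\{u(k)>\theta/4\}\cap B_{R/4}$ satisfy $|O_k|\le V_1$ for $k\le t$.

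Call an even time $k$ a \emph{success} if $|O_k|>V_1$ or $U_{k,k+2}(\frac\theta4\vee1_{O_k})\le3\theta/4$. By Lemma \ref{lem:quench}, each even time is a success with probability at least $q_0$, conditionally on $\cF_k$. Hence, except with probability $O(M^{-N})$, either $t\le\sqrt M$ or there is a success $k\in[t-\sqrt M,t-2]$. In the second case $|O_k|\le V_1$ on the event under consideration, so (\ref{eq:fin}) gives
\[
u(t,0)\le U_{k,t}\big(\tfrac\theta4\vee1_{O_k}\big)(0)+e^{-R/4}\le\tfrac{3\theta}4+e^{-R/4}<\theta .
\]
In the first case (\ref{eq:fin}) gives $u(t,0)\le\theta/8+e^{-R}$ directly. \qed

To iterate this estimate we use a weighted heat content. Put
\[
a=\frac{(d+2)\log M}R,\qquad\cL(t)=\int u(t,x)e^{-a|x|}\,dx .
\]

\begin{lem}\label{lem:weight}
One can fix $M$ and $\Lambda\ge1$ so that the following holds for all $u_0$ and all $\rho>0$. Let $\chi$ be the indicator that one of $u(1),\dots,u(M)$ has a spark at some point of $B_\rho$. Then
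\[
E_Q\big[\Lambda^{-\chi}\cL(M)\big]\le e^{ac_0M/2}\cL(0)+Ce^{-a\rho/2}.
\]
\end{lem}

\pf Let $w_t=\cP_{t,M}^*e^{-a|\cdot|}$, where the star denotes the adjoint. By (\ref{eq:nash}) the adjoint is also a Markov operator. Since $a^2M\le1$, Jensen's inequality, stationarity and Lemma \ref{lem:X}(i) give $E_Q[w_t(y)^2]\le Ce^{-2a|y|}$. In particular $E_Q\cL(M)\le Ce^{LM}\cL(0)$, by (\ref{eq:comp}). We take $\Lambda=2Ce^{LM}$, so that the event $\{\chi=1\}$ contributes at most $\cL(0)/2$.

Let $q(t,y)=Q(u(t,y)>\theta,\ \chi=0\,|\,\cF_1)$. By (\ref{eq:duh}) and the Cauchy-Schwarz inequality,
\begin{equation}\label{eq:L}
E_Q[(1-\chi)\cL(M)\,|\,\cF_1]\le C\cL(1)+C\int_1^M\!\!\int q(t,y)^{1/2}e^{-a|y|}\,dy\,dt .
\end{equation}
Let $\mathcal J$ be the set of $j\in\Z^d$ with $\sup_{I_j}u(1)>\theta/8$. By (\ref{eq:comp}) and Lemma \ref{lem:X}(ii),
\[
E_Q\sum_{j\in\mathcal J}e^{-a|j|}\le C\cL(0).
\]
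Let $y\in B_\rho$ be at distance $r$ from $\mathcal J$. If $r\ge R+\sqrt d$, then $q(t,y)=O(M^{-N})$ for every $N$, by Lemma \ref{lem:block}. Also $u(t,y)\le\theta/8+e^{LM}P^{t,y}(X_{t-1}^*\ge r-\sqrt d)$. So Lemma \ref{lem:X}(i) gives $q(t,y)\le Ce^{-2r}$ for $r\ge C'M$, with a suitable $C'$. Since $e^{aC'M}$ is a fixed power of $M$, these bounds give
\[
\int_{B_\rho}q(t,y)^{1/2}e^{-a|y|}\,dy\le CM^de^{aR}\sum_{j\in\mathcal J}e^{-a|j|}.
\]
Outside $B_\rho$ we use $q\le1$. Taking expectations in (\ref{eq:L}), we find
\[
E_Q[(1-\chi)\cL(M)]\le CM^{d+1}e^{aR}\cL(0)+C_Me^{-a\rho/2},
\]
with $C$ independent of $M$. As $e^{aR}=M^{d+2}$, the first coefficient is at most $\frac12e^{2aR}=\frac12e^{ac_0M/2}$ for large $M$. \qed

We now prove Proposition \ref{prop:cone}. Let $\rho=\ell^5$. By a union bound and translation, it suffices to treat the sources $(s,y)$ with
\begin{equation}\label{eq:cell}
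y\in I_0,\qquad1\le s-n_*M\le M+1,
\end{equation}
for a fixed integer $n_*\ge0$ in range. When $n_*=0$ we also allow $0\le s\le1$. Put $\rho_n=\rho+2c_0M(n_*-n)$. We claim that w.o.p., if such a source exists, then some ball $B(y',\ell)$ is hot at an integer time $k$ with
\begin{equation}\label{eq:seed}
k\le s+\ell^3,\qquad|y'-y|\le2\rho+2c_0(s-k).
\end{equation}

If $u_0$ does not vanish on $B_{\rho_0}$, this holds with $k=0$, since $u_0$ is admissible. So assume $u_0=0$ on $B_{\rho_0}$. If $n_*=0$, there is no such source, by (\ref{eq:fin}). Let $n_*\ge1$. Call an integer in $(nM,(n+1)M]$, $0\le n<n_*$, a \emph{spark time} if the solution then has a spark at a point of $B_{\rho_n}$. Let $\mathcal N$ be the number of spark times.

Starting from the first spark time, select successive spark times more than $\ell^3$ apart. These are stopping times. By Lemma \ref{lem:ignite}, each leads with conditional probability at least $p$ to a hot ball that satisfies (\ref{eq:seed}). So the probability that $\mathcal N>2\ell^4$ and no such ball appears is at most $(1-p)^\ell$.

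On the other hand, $\cL(0)\le Ce^{-a\rho_0/2}$. Apply Lemma \ref{lem:weight} to the successive blocks $[nM,(n+1)M]$, with radius $\rho_n$. This gives
\[
E_Q\big[\Lambda^{-\mathcal N}\cL(n_*M)\big]\le C\sum_{n=0}^{n_*}e^{ac_0M(n_*-n)/2}\,e^{-a\rho_n/2}\le Ce^{-a\rho/2}.
\]
Hence w.o.p.\ the bound $\mathcal N\le2\ell^4$ implies $\cL(n_*M)\le\Lambda^{2\ell^4}e^{-a\rho/4}\le e^{-\ell}$. In that case (\ref{eq:comp}), (\ref{eq:nash}) and (\ref{eq:G}) give $u<\theta$ on the set (\ref{eq:cell}). This proves the claim.

Let $t\ge s+\ell^6$ and $|x-y|\le c_0(t-s)$. By (\ref{eq:seed}), we have $t\ge k+\ell$ and $|x-y'|\le2c_0(t-k)$, because $2\rho\le c_0\ell^6$. Lemma \ref{lem:growth}(i) gives $u(t,x)>1-T^{-2}$. \qed

\section{Conclusions}

In renewing nondegenerate incompressible flows in three or more dimensions, ignition fronts have a deterministic speed and follow an effective geometric motion. By (\ref{eq:rate}), one arrival time over a distance $r$ determines the speed up to an error $O(r^{-1/6+\eps})$, with high probability.

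Several questions remain open. The exponent $5/6$ comes from balancing errors, and we do not expect it to be sharp. In two dimensions a heat source of bounded strength can warm an unbounded area, so Lemma \ref{lem:block} needs a different proof. For stationary flows without renewal times one would need conditional versions of the estimates in Section 6. Finally, the dependence of $c^*$ on the intensity and correlation time of the flow, studied for KPP fronts in \cite{NX1}, can now be investigated for combustion fronts in these flows.

\section{Appendix A: Estimates on the Diffusion $X$}

\noindent{\bf Proof of Lemma \ref{lem:X}:} If $X_2^*\ge r$, then either $\sup_{s\le2}|W_s|\ge r/2$, or $|b|\ge r/4$ somewhere in $[t-2,t]\times B(x,r)$. By A4,
\begin{equation}\label{eq:one}
E_Q\sup_{x\in I_j}P^{t,x}(X_2^*\ge r)\le Ce^{-cr^2}.
\end{equation}
Let $\Gamma(t,x;s,y)$ be the kernel of $\cP_{s,t}$. Since $\nabla\cdot b=0$, as a function of $(t,x)$ it is the density of the forward diffusion with drift $-b$ started at $(s,y)$. That diffusion also satisfies (\ref{eq:one}).

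(i) By stationarity in $x$,
\[
E_Q\int\Gamma(t,0;s,y)\,b(s,y)\,dy=E_Q\int\Gamma(t,-y;s,0)\,b(s,0)\,dy=E_Q\,b(s,0)=0 .
\]
So the increments of $X$ have mean zero under the averaged law $E_QP^{t,x}$. By A1 and A3, its increments across different renewal intervals are independent. They have Gaussian tails by (\ref{eq:one}), and a density by (\ref{eq:nash}). The exponential maximal inequality gives (i) for the maximum over renewal times. Oscillations within the intervals add at most $C(1+s)e^{-cr^2}$ to the probability. This is of the required form when $r^2\ge1+s$, and otherwise there is nothing to prove.

(ii) Write $\Gamma(1,x;0,y)=\int\Gamma(1,x;\frac12,z)\,\Gamma(\frac12,z;0,y)\,dz$. Both factors are bounded by (\ref{eq:nash}), and both are probability densities in $z$. One of $|z-x|$, $|z-y|$ is at least $|x-y|/2$. So (\ref{eq:one}) and its forward version give $E_Q\sup_{x\in I_j}\Gamma(1,x;0,y)\le Ce^{-c|y-j|^2}$.

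(iii) The bound on $b$ holds w.o.p.\ by A4 and a union bound over unit cells. The second bound is trivial for $r^2\le\log^3T$ if $c\le1$. For larger $r$, the bound on $b$ gives $P^{t,x}(X_2^*\ge r/2)\le Ce^{-cr^2}$. Let $k$ be the integer with $1\le t-k<2$. The density of $X_{t-k}$ is bounded, so
\[
P^{t,x}(X_s^*\ge r)\le Ce^{-cr^2}+C\int_{B(x,r)}P^{k,y}(X_s^*\ge r/2)\,dy .
\]
After adjusting constants we may take $x\in\Z^d$ and $r,s\in\Z$ in the last integral. By (i) and Markov's inequality, it exceeds $e^{\log^2T-c'r^2/(1+s)}$ with probability at most $Cr^de^{-\log^2T-c'r^2/(1+s)}$. Summing over all $r$ and over $k,x,s$ in range proves (iii). \qed

\begin{lem}\label{lem:avg}
Let $0\le\varphi\le1$ have Lipschitz constant at most $n^{-1/2}$. Except with probability $O(n^{-N})$ for every $N$, we have $|\cP_{0,n}\varphi-\bar\cP^n\varphi|\le n^{-1/8}$ on $B_{n^3}$.
\end{lem}

\pf Let $n'=n-1$. Then
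\[
h:=\cP_{0,n'}\varphi-\bar\cP^{n'}\varphi=\sum_{k=1}^{n'}\cP_{k,n'}\xi_k,\qquad\xi_k=(\cP_{k-1,k}-\bar\cP)\,\bar\cP^{k-1}\varphi .
\]
The field $\xi_k$ is centered and independent of $\cP_{k,n'}$. Define $\xi_k'(y)$ like $\xi_k(y)$, but with the diffusion stopped on leaving $B(y,\log n)$. By (\ref{eq:one}), $\|\xi_k(y)-\xi'_k(y)\|_{L^p(Q)}\le C_pn^{-2}$. The field $\xi_k'$ is centered, is bounded by $2n^{-1/2}\log n$, and has range of dependence $O(\log n)$.

Divide $\R^d$ into cubes of side $C\log n$, in $2^d$ classes such that the cubes within a class are independent. By (\ref{eq:nash}), the measure $\Gamma(n',x;k,\cdot)$ gives each cube mass at most $C(n-k)^{-d/2}\log^dn$. The sum of the squares of these masses obeys the same bound. Hoeffding's inequality, applied conditionally on $\cP_{k,n'}$, gives
\[
\|h(x)\|_{L^p(Q)}\le C_p\sum_{k=1}^{n'}\Big(n^{-2}+n^{-1/2}(n-k)^{-d/4}\log^{1+d/2}n\Big)\le C_pn^{-1/5},
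\]
since $d\ge3$. So w.o.p.\ the set $\{|h|>n^{-1/6}\}\cap B_{2n^3}$ has volume at most $1/n$. On $\cG_n$, (\ref{eq:nash}) and (\ref{eq:G}) then give $|\cP_{n',n}h|\le2n^{-1/6}$ and $|\xi_n|\le Cn^{-1/2}\log^2n$ on $B_{n^3}$. Finally, $\cP_{0,n}\varphi-\bar\cP^n\varphi=\cP_{n',n}h+\xi_n$. \qed

\section{Appendix B: Small Transition Probabilities}

We prove Lemma \ref{lem:kernel}, beginning with a deterministic inequality. Let $P$ and $P'$ be the laws on $[0,n]$ of two diffusions with unit diffusion matrix, bounded drifts and the same starting point. Suppose that the difference $\delta_s$ of their drifts satisfies $|\delta_s|\le\beta_j$ for $s\in[j-1,j]$. If $P(\mathcal A)>0$, then
\begin{equation}\label{eq:ent}
\log P'(\mathcal A)\ge\log P(\mathcal A)-\sum_{j=1}^n\Big(\beta_j\alpha_j+\frac{\beta_j^2}2\Big),\qquad\sum_{j=1}^n\alpha_j^2\le2|\log P(\mathcal A)|,
\end{equation}
where the numbers $\alpha_j\ge0$ depend only on $P$ and $\mathcal A$.

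Indeed, $\hat P=P(\cdot\,|\,\mathcal A)$ has relative entropy $|\log P(\mathcal A)|$ with respect to $P$. Under $\hat P$ the driving Brownian motion acquires a drift $h$, and $\frac12\hat E\int|h_s|^2ds$ is at most this entropy \cite{Fo}. Set $\alpha_j^2=\hat E\int_{j-1}^j|h_s|^2ds$. Girsanov's formula gives
\[
P'(\mathcal A)=P(\mathcal A)\,\hat E\exp\Big(\int_0^n\delta_s\cdot dW_s-\frac12\int_0^n|\delta_s|^2ds\Big).
\]
The Jensen and Cauchy-Schwarz inequalities now give (\ref{eq:ent}).

The case $n=0$ of the lemma is trivial. For $n\ge1$, the hypothesis and (\ref{eq:G}) imply $|z|^2\le Cmn$, so we consider only such $z$. Let $\beta=\log^2T$, and replace $b$ by $b1_{\{|b|\le\beta\}}$. On $\cG_T$ this changes the probabilities in the lemma by at most $e^{-T}$, which is negligible compared with $\eta^4$. For the truncated flow and $x\in I_i$ put
\[
F(k,x)=\log P^{k,x}(X_n\in I_{i+z}).
\]
For Brownian motion this logarithm is at least $-Cm$. So (\ref{eq:ent}) gives $|F|\le Cm\beta^2$ for every realization of the flow.

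Let $X'$ start from $x'\in I_i$. The process $X'_s-(x'-x)(1-s)_+$ starts from $x$ and agrees with $X'$ for $s\ge1$. Its drift differs from that of $X$ only for $s\le1$, and by at most $2\beta+\sqrt d$. By (\ref{eq:ent}),
\begin{equation}\label{eq:osc}
|F(k,x)-F(k,x')|\le C\sqrt m\,\beta^2,\qquad x,x'\in I_i .
\end{equation}

Now regard $F=F(k,i)$ as a function of the independent fields $\omega=(b_{k-1},\dots,b_{k-n})$. By (\ref{eq:ent}), with $a_j=2\beta\alpha_j+2\beta^2$,
\[
F(\omega)\le F(\omega')+\sum_{j:\ \omega_j\ne\omega_j'}a_j(\omega),\qquad\sum_ja_j(\omega)^2\le v:=Cm\beta^4 .
\]
For any function with this property on a product space, Talagrand's convex distance inequality \cite{Ta} gives
\[
Q(|F-{\rm med}\,F|\ge\lambda)\le4e^{-\lambda^2/(4v)} .
\]
For $\lambda=\frac14\sqrt m\log^5T$ the right side is at most $4e^{-c\log^2T}$. By stationarity the median depends only on $n$ and $z$. A union bound over $k,i,n,z$, together with (\ref{eq:osc}), proves the lemma. \qed

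\end{document}
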